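\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Symp}{Symp}

\title{Lagrangian three-spheres and generic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

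\maketitle

\begin{abstract}
We prove that every spherical object in the $3$-Calabi--Yau category of a symmetric quiver, with an arbitrary formal potential, has a non-zero and sign-coherent class in the Grothendieck group. It follows that Lagrangian rational homology spheres are homologically essential in any Weinstein $6$-manifold with connective wrapped Fukaya category and vanishing intersection form. For these manifolds we also show that the group generated by Dehn twists surjects onto the free abelian group on the homology classes of Lagrangian spheres, taken up to sign. The proofs deform the potential until each spherical object becomes a simple module.
\end{abstract}

\section{Introduction}

This paper concerns the question of whether a Lagrangian three-sphere can be null-homologous. There are two well-known settings for it. Smith and Thomas pointed out that no example was known in a Calabi--Yau threefold \cite[Section 4]{SmithThomas}; such a sphere could be used on its own in the symplectic conifold transition of \cite{STY}. In a Weinstein manifold, the regular Lagrangian conjecture \cite{EGL} would imply that every closed oriented exact Lagrangian is homologically essential. The algebraic form of the question asks when a spherical object of a $3$-Calabi--Yau category has non-zero class.

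Positive answers have come from two sources. The first is symmetry. Seidel--Solomon \cite{SeidelSolomon} and Seidel \cite{SeidelDilations} constrain Lagrangian spheres using a dilation, and Li \cite{Li} obtains essentiality results using the cyclic analogue of a dilation. For a quiver with potential, a dilation is supplied by quasi-homogeneity of the potential. The second source is classification. This has been carried out for $A_2$ plumbings \cite{AbouzaidSmith}, for double bubble plumbings \cite{SmithWemyss}, for the conifold smoothing \cite{KeatingSmith}, and for the null categories of threefold flops \cite{HaraWemyss}. In the last three cases the Euler form vanishes, so spherical twists act trivially on classes, and the classes of spherical objects turn out to be effective up to sign.

We show that this conclusion holds for every $3$-Calabi--Yau category with a finite-length heart and vanishing Euler form. The potential need not have any symmetry, the Jacobi algebra may be infinite-dimensional or wild, and we do not classify the spherical objects. This answers the question for Weinstein $6$-manifolds whose wrapped category is connective and whose intersection form is zero. It does not answer the question of Smith and Thomas for closed Calabi--Yau threefolds; we explain what it gives in the compact case in Section \ref{sec:compact}.

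We first describe the geometric and algebraic settings, and then state the results.

\subsection{Connective Weinstein manifolds}

Let $M$ be a Weinstein manifold of finite type and real dimension $6$, with a trivialization of its canonical bundle. Let $\cW(M)$ be its $\Z$-graded wrapped Fukaya category over $\C$. The grading of a Lagrangian brane determines an orientation.

\begin{defn}\label{def:connective}
We call $M$ \emph{connective} if $\cW(M)$ is split-generated by branes $D_1,\ldots,D_s$ such that $HW^k(D_i,D_j)=0$ for all $i,j$ and all $k>0$.
\end{defn}

\begin{rem}
Cotangent bundles of closed oriented $3$-manifolds are connective \cite{Abouzaid}, as is the conifold smoothing \cite{CPU,KeatingSmith}. By the surgery formula \cite{BEE}, so is any manifold obtained from the ball by attaching handles along a Legendrian link whose Reeb chords all have non-negative homological degree.
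\end{rem}

A Lagrangian rational homology sphere $L\subset M$ is exact, spin, and has vanishing Maslov class. It therefore defines an object of $\cW(M)$, whose endomorphism space is $H^*(L;\C)\cong\C\oplus\C[-3]$.

\subsection{Balanced collections}

Let $\cC$ be a triangulated dg or $A_\infty$ category over $\C$ whose morphism complexes have finite-dimensional total cohomology. We assume that $\cC$ has a strong proper Calabi--Yau structure of dimension $3$, which is called a right Calabi--Yau structure in \cite{BravDyckerhoff}. We write $\Hom^k$ for the cohomology of the morphism complexes and $\chi$ for the Euler form. An object $F$ is \emph{spherical} if $\Hom^*(F,F)\cong\C\oplus\C[-3]$, and then $T_F$ denotes its twist functor \cite{SeidelThomas}.

\begin{defn}
A finite collection $\cS=(S_1,\ldots,S_r)$ of objects of $\cC$ is \emph{balanced} if, for all $i$ and $j$,
\begin{itemize}
\item $\Hom^k(S_i,S_j)=0$ for $k<0$;
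\item $\Hom^0(S_i,S_j)$ is $\C$ for $i=j$, and is zero otherwise;
\item $\chi(S_i,S_j)=0$.
\end{itemize}
We write $\langle\cS\rangle$ for the triangulated subcategory generated by $\cS$.
\end{defn}

The first two conditions hold for pairwise non-isomorphic simple objects in the heart of a $t$-structure. Conversely, they imply that the $S_i$ are the simple objects of a finite-length heart in $\langle\cS\rangle$. Thus $K_0\langle\cS\rangle=\Z^r$, with basis $[S_i]$.

\subsection{Main results}

\begin{thm}\label{thm:class}
Let $\cS$ be a balanced collection, and let $F\in\langle\cS\rangle$ be spherical. Then
$$[F]=\pm\sum_{i=1}^r n_i[S_i]\in K_0\langle\cS\rangle,$$
where the $n_i$ are non-negative integers, not all zero.
\end{thm}

\begin{thm}\label{thm:twists}
Let $\cS$ be a balanced collection, and let $F_1,\ldots,F_m\in\langle\cS\rangle$ be spherical. Suppose that
$$\Phi=T_{F_{j_1}}^{\epsilon_1}\circ\cdots\circ T_{F_{j_\ell}}^{\epsilon_\ell},\qquad\epsilon_p=\pm1,$$
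satisfies $\Phi(F_j)\cong F_j$ for every $j$. Then for each $\gamma\in K_0\langle\cS\rangle$, the sum of those $\epsilon_p$ for which $[F_{j_p}]=\pm\gamma$ is zero.
\end{thm}

Both theorems are proved in Section \ref{sec:simple}. The category $\langle\cS\rangle$ is described by a symmetric quiver with potential. We perturb the potential, allowing linear and quadratic terms. For a generic perturbation, the simple modules of bounded dimension are spherical and mutually orthogonal (Proposition \ref{prop:generic}). A spherical object survives the perturbation (Proposition \ref{prop:deform}), so it must turn into a shift of one of these simple modules.

The model for this perturbation is the deformation of a contractible curve into disjoint $(-1,-1)$-curves \cite{BKL}. Its algebraic counterpart, the deformation of a contraction algebra into a semisimple algebra, is due to Hua and Toda \cite{HuaToda}. The corresponding numerical invariants of symmetric quivers with potential are studied in \cite{Davison}. Here we follow arbitrary spherical complexes through the deformation, with no finiteness assumption on the Jacobi algebra.

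To apply these theorems, suppose that $M$ is connective, and let $A$ be the endomorphism $A_\infty$ algebra of $D_1\oplus\cdots\oplus D_s$. Let $\cP(M)$ be the category of $A$-modules with finite-dimensional total cohomology. Closed exact branes embed fully faithfully into $\cP(M)$ by the Yoneda functor.

\begin{prop}\label{prop:wrapped}
Suppose that $M$ is connective and that the intersection form on $H_3(M;\Z)$ vanishes. Then $\cP(M)$ satisfies our assumptions on $\cC$. Any finite set of its objects lies in $\langle\cS\rangle$ for some balanced collection $\cS$ of simple $H^0(A)$-modules.
\end{prop}

The proof is in Section \ref{sec:wrapped}. The Calabi--Yau structure comes from Ganatra's cyclic open--closed map \cite{Ganatra}.

\begin{thm}\label{thm:essential}
Under the hypotheses of Proposition \ref{prop:wrapped}, let $L\subset M$ be a Lagrangian rational homology sphere. Then $L$ can be oriented so that the intersection numbers $D_i\cdot L$ are all non-negative and not all zero. In particular, $[L]\neq0$ in $H_3(M;\Q)$.
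\end{thm}
\begin{proof}
Choose $\cS$ as in Proposition \ref{prop:wrapped} with $L\in\langle\cS\rangle$, and let $e_i\in H^0(A)$ be the idempotent belonging to $D_i$. By Theorem \ref{thm:class},
$$\chi\big(HF^*(D_i,L)\big)=\pm\sum_j n_j\dim(S_je_i),$$
with a sign independent of $i$. The sum on the right is non-negative for every $i$ and positive for some $i$. The left-hand side equals $D_i\cdot L$ up to a universal sign.
\end{proof}

\begin{thm}\label{thm:dehn}
Under the same hypotheses, let $G\subset\pi_0\Symp_c(M)$ be the subgroup generated by Dehn twists in Lagrangian spheres. Let $\Sigma\subset H_3(M;\Z)/\{\pm1\}$ be the set of classes of those spheres. There is a surjective homomorphism
$$G\to\bigoplus_{\gamma\in\Sigma}\Z$$
which sends the twist in $L$ to the basis element indexed by $\pm[L]$. In particular, $G$ is not finitely generated if $\Sigma$ is infinite.
\end{thm}
\begin{proof}
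Consider a word in the twists in $L_1,\ldots,L_m$ which is trivial in $G$. We must show that its exponent sum over each element of $\Sigma$ is zero. Grade compactly supported symplectomorphisms so that they are trivial at infinity. The word then fixes each $L_j$ as an object of the Fukaya category. A Dehn twist acts on closed exact branes by the corresponding spherical twist \cite[Corollary 17.17]{SeidelBook}. By Proposition \ref{prop:wrapped} and Theorem \ref{thm:twists}, the exponent sum vanishes over each element of $K_0\langle\cS\rangle/\{\pm1\}$.

The class of $L_j$ in $K_0\langle\cS\rangle$ determines its intersection numbers with the cocores of a handle decomposition of $M$. These determine its class in $H_3(M;\Z)$, so the required exponent sums vanish too.
\end{proof}

For the conifold smoothing, infinite generation was proved by Keating and Smith \cite{KeatingSmith}, who obtain much finer information about the group from mirror symmetry.

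\begin{rem}
The assertion about signs in Theorem \ref{thm:class} requires the Euler form to vanish. For an $A_2$ configuration, the objects $T_{S_1}^{\pm1}(S_2)$ have classes $[S_2]+[S_1]$ and $[S_2]-[S_1]$, in some order. We do not know whether the assertion $[F]\neq0$ holds for every quiver with potential.
\end{rem}

\subsection{Implications for compact Calabi--Yau threefolds}\label{sec:compact}

Theorem \ref{thm:class} only asks that the Euler form vanish on the objects from which $F$ is built. It therefore applies to some objects in categories with non-degenerate Euler form.

\begin{cor}\label{cor:stability}
Suppose that $\cC$ has a locally finite stability condition \cite{Bridgeland} with central charge $Z$. Let $F$ be a spherical object whose Harder--Narasimhan factors have phases in a single coset $\phi+\Z$. If $\chi$ vanishes on pairs of stable factors of $F$, then $Z(F)\neq0$.
\end{cor}
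\begin{proof}
After shifting them to phase $\phi$, the distinct stable factors form a balanced collection. Their central charges lie on one open ray, so the claim follows from Theorem \ref{thm:class}.
\end{proof}

\begin{cor}\label{cor:curves}
Let $X$ be a smooth complex projective threefold with trivial canonical bundle, and let $F\in D^bCoh(X)$ be spherical. Suppose that the non-zero cohomology sheaves of $F$ are one-dimensional and semistable of a common slope. Then one of $\pm\ch_2(F)$ is the class of a non-zero effective curve.
\end{cor}
\begin{proof}
The category $D^bCoh(X)$ has a strong proper Calabi--Yau structure \cite{BravDyckerhoff}. The Euler form vanishes on one-dimensional sheaves by Riemann--Roch. Hence the distinct stable factors of the cohomology sheaves form a balanced collection, and Theorem \ref{thm:class} applies.
\end{proof}

The curves in Corollary \ref{cor:curves} need not be rational, rigid or contractible. For a general spherical object on a compact threefold, the stable factors have unrelated phases and non-zero Euler pairings, and our argument does not apply.

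\section{Algebraic preliminaries}

Gradings are cohomological, and brackets are graded commutators. Modules over path algebras are left modules.

\subsection{Quivers with potential}

Let $Q$ be a finite quiver with vertices $1,\ldots,r$. It is \emph{symmetric} if there are equally many arrows $i\to j$ and $j\to i$, for all $i$ and $j$. We write $\Lambda$ for its path algebra, $R=\bigoplus_i\C e_i$ for the span of the trivial paths, and $\Lambda_{\le N}$ for the span of the paths of length at most $N$.

A \emph{polynomial potential} is an element $W\in\Lambda$, and a \emph{formal potential} is an element of the completion of $\Lambda$ by path length. The cyclic derivative with respect to an arrow $a$ is defined on a path $p$ by $\partial_ap=\sum_{p=uav}vu$. It vanishes unless $p$ is a cycle.

The Ginzburg algebra $\Gamma(W)$ of \cite{Ginzburg} is obtained from $\Lambda$ by adjoining a reversed arrow $a^*$ of degree $-1$ for each arrow $a$, and a loop $t_i$ of degree $-2$ at each vertex. Its differential is
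$$d_Wa=0,\qquad d_Wa^*=\partial_aW,\qquad d_Wt_i=e_i\Big(\sum_a[a,a^*]\Big)e_i.$$
We complete by path length when $W$ is formal, and do not complete when $W$ is polynomial. The identity $\sum_a[a,\partial_aW]=0$ gives $d_W^2=0$ for every $W$, over any commutative coefficient ring. For polynomial $W$, the Jacobi algebra is $J(W)=H^0\Gamma(W)=\Lambda/(\partial_aW)$.

\subsection{Morphism complexes}\label{sec:complexes}

A \emph{finite module} over $\Gamma(W)$ is a finite-dimensional graded $R$-module $V$, together with an $R$-linear endomorphism $d$ of degree $1$ and a graded action $\rho$ extending that of $R$, such that
\begin{equation}\label{eq:MC}
d^2=0,\qquad[d,\rho(x)]=\rho(d_Wx).
\end{equation}
If $W$ is formal, we require all sufficiently long paths to act by zero. The \emph{class} of $V$ is the vector $[V]=(\chi(e_iV))_i\in\Z^r$. It depends only on the underlying graded $R$-module.

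For finite modules $V$ and $V'$, let $\Der^k(V,V')$ be the space of linear maps $\varphi:\Gamma(W)\to\Hom_\C(V,V')$ of degree $k$ which vanish on $R$ and satisfy
$$\varphi(xy)=\varphi(x)\rho(y)+(-1)^{k|x|}\rho'(x)\varphi(y).$$
In the formal case they are required to be continuous. Such a map is freely determined by its values on the generators $a,a^*,t_i$. We set
\begin{align*}
C^k(V,V')&=\Hom^k_R(V,V')\oplus\Der^{k-1}(V,V'),\\
D(f,\varphi)&=\big([d,f],\ \ad f-\delta\varphi\big),
\end{align*}
where
$$(\ad f)(x)=[f,\rho(x)],\qquad(\delta\varphi)(x)=[d,\varphi(x)]-(-1)^{|\varphi|}\varphi(d_Wx).$$
In each bracket, the structure maps of $V'$ are used on the left and those of $V$ on the right. The complex $C(V,V')$ is finite-dimensional, and its differential is polynomial in the structure maps and the coefficients of $W$.

For polynomial $W$, the complex $C(V,V')$ computes $\RHom_{\Gamma(W)}(V,V')$. Indeed, it is obtained from the standard bimodule resolution of the semi-free algebra $\Gamma=\Gamma(W)$, namely the cone of $\Omega^1_R\Gamma\to\Gamma\otimes_R\Gamma$. As $\Gamma$ is non-positively graded, its derived category has a standard $t$-structure whose heart is the category of $J(W)$-modules.

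\begin{lem}\label{lem:duality}
Let $Q$ be symmetric and $W$ polynomial. Let $S$ and $T$ be finite-dimensional simple $J(W)$-modules with $H^1C(S,T)=0$. Then $H^*C(S,T)$ is $\C\oplus\C[-3]$ if $S\cong T$, and is zero otherwise.
\end{lem}
\begin{proof}
The complex lies in degrees $0$ to $3$, and has the form
$$\Hom_R(S,T)\to\bigoplus_{a:i\to j}\Hom(e_iS,e_jT)\to\bigoplus_{a:i\to j}\Hom(e_jS,e_iT)\to\Hom_R(S,T).$$
Up to sign, the last map sends $\varphi$ to $\sum_a(a\varphi(a^*)-\varphi(a^*)a)$. Under the trace pairing its transpose is, up to sign, the first map of $C(T,S)$. Thus $H^0=\Hom_\Lambda(S,T)$ and $H^3=\Hom_\Lambda(T,S)^\vee$. By Schur's lemma these both have dimension $1$ if $S\cong T$, and both vanish otherwise. The Euler characteristic of the complex is zero because $Q$ is symmetric. Hence $\dim H^2=\dim H^1=0$.
\end{proof}

The middle map in this complex sends $\varphi$ to $(\varphi(\partial_aW))_a$. So $H^1C(S,T)$ is the space of derivations $\Lambda\to\Hom_\C(S,T)$ which vanish on $R$ and on every $\partial_aW$, modulo inner derivations.

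\subsection{Twisted complexes}\label{sec:twisted}

Suppose that all terms of $W$ have length at least $3$. Let $\cB(Q,W)$ be the strictly unital minimal $A_\infty$ category Koszul dual to $\Gamma(W)$. Its objects are the vertices of $Q$. Its morphism spaces are spanned by the identities and by elements of degrees $1,2,3$ dual to $a,a^*,t_i$. On the latter elements, the operation $\mu^k$ is the transpose of the part of $d_W$ of length $k$.

We use the following structure theorem of Kontsevich and Soibelman \cite[Theorem 10.2.2]{KSNotes}, \cite[Section 8.1]{KSStability}; see also Van den Bergh \cite{VdB}.

\begin{thm}\label{thm:KS}
Let $S_1,\ldots,S_r\in\cC$ satisfy the first two conditions in the definition of a balanced collection. Then the full subcategory on these objects is quasi-isomorphic to $\cB(Q,W)$. Here $Q$ is the quiver whose arrows are dual to bases of the spaces $\Hom^1(S_i,S_j)$, and $W$ is a formal potential whose terms have length at least $3$.
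\end{thm}

Serre duality gives
$$\chi(S_i,S_j)=\dim\Hom^1(S_j,S_i)-\dim\Hom^1(S_i,S_j),$$
so the quiver of a balanced collection is symmetric.

By Theorem \ref{thm:KS}, each object $F\in\langle\cS\rangle$ is represented by a one-sided twisted complex over $\cB(Q,W)$. The components of its differential make its multiplicity space $V$ into a finite module, the Maurer--Cartan equation being \eqref{eq:MC}. We have $[F]=[V]$, and the morphism complex between two twisted complexes is $C(V,V')$. For polynomial $W$, this is the usual Koszul duality identification of the category of twisted complexes with the subcategory of $D(\Gamma(W))$ generated by the vertex modules.

\begin{lem}\label{lem:truncate}
It suffices to prove Theorems \ref{thm:class} and \ref{thm:twists} for twisted complexes over $\cB(Q,W)$, with $Q$ symmetric and $W$ polynomial.
\end{lem}
\begin{proof}
The differential of a one-sided twisted complex is strictly triangular. Consequently, the Maurer--Cartan equations, morphism complexes and compositions for finitely many twisted complexes involve only finitely many of the operations $\mu^k$. We apply this to the given spherical objects. For Theorem \ref{thm:twists}, we also include the successive cones defining the objects $\Phi(F_j)$, and the morphisms and homotopies exhibiting $\Phi(F_j)\cong F_j$. Discarding the terms of $W$ of length greater than $N$ leaves $\mu^k$ unchanged for $k<N$. For large $N$ it therefore preserves all the hypotheses, and it does not change any classes.
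\end{proof}

\section{Generic potentials separate simple modules}

In this section $Q$ is symmetric. We regard $\Lambda_{\le N}$ as an affine space of potentials. The modules which occur are not assumed to be nilpotent.

\begin{prop}\label{prop:generic}
Let $n\ge1$ and $N\ge12n^2+2$. There is a dense Zariski open subset of $\Lambda_{\le N}$ such that, for $W$ in this subset,
$$H^1C(S,T)=0$$
for all simple $J(W)$-modules $S$ and $T$ of dimension at most $n$.
\end{prop}

We begin with an interpolation lemma. Let $k\in\{1,2\}$, and let $P_1,\ldots,P_k$ be pairwise non-isomorphic simple $\Lambda$-modules of dimension at most $n$. Let $I\subset\Lambda$ be the annihilator of $P=\bigoplus_iP_i$. We represent elements of
$$E_{ij}=\Ext^1_\Lambda(P_i,P_j)$$
by derivations $\varphi:\Lambda\to\Hom_\C(P_i,P_j)$ vanishing on $R$. For $x\in I$ and $u,v\in\Lambda$, we have $\varphi(uxv)=u\varphi(x)v$. Inner derivations vanish on $I$. Evaluation therefore defines a map of $\Lambda$-bimodules
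$$\ev:I\to\bigoplus_{i,j}E_{ij}^\vee\otimes\Hom_\C(P_i,P_j).$$

\begin{lem}\label{lem:jets}
The restriction of $\ev$ to $I\cap\Lambda_{\le6n^2+1}$ is surjective.
\end{lem}
\begin{proof}
By the density theorem, $\Lambda/I=\prod_i\End_\C(P_i)$. The bimodules $\Hom_\C(P_i,P_j)$ are therefore simple and pairwise non-isomorphic. If $\ev$ were not surjective, some non-zero class $[\varphi]\in E_{ij}$ would vanish on $I$. The corresponding extension would be a module over the semisimple algebra $\Lambda/I$, so it would split. This contradiction shows that $\ev$ is surjective.

Put $b=2n^2$. The images of the spaces $\Lambda_{\le j}$ in $\Lambda/I$ increase strictly until they fill it, so $\Lambda_{\le b}$ surjects onto $\Lambda/I$. Let $I'$ be the ideal generated by $I\cap\Lambda_{\le b+1}$. Each path of length $b+1$ is congruent modulo $I'$ to an element of $\Lambda_{\le b}$. By induction on length we obtain $\Lambda=\Lambda_{\le b}+I'$, and hence $I=I'$.

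Thus the image of $\ev$ is spanned by the elements $u\ev(x)v$ with $x\in I\cap\Lambda_{\le b+1}$. They depend on $u$ and $v$ only modulo $I$, so we may take $u,v\in\Lambda_{\le b}$. Then $uxv\in I\cap\Lambda_{\le3b+1}$.
\end{proof}

\begin{lem}\label{lem:fibre}
For $N\ge12n^2+2$, the potentials $W\in\Lambda_{\le N}$ for which each $P_i$ is a $J(W)$-module form a linear subspace of codimension $\sum_i\dim E_{ii}$. This subspace contains a potential for which $H^1C(P_1,P_k)=0$.
\end{lem}
\begin{proof}
Consider the function $\rho\mapsto\tr\rho(W)$ on a vector space of representations of $Q$. A tangent vector at $\rho$ is the same as a derivation $\varphi$, and the derivative in this direction is
\begin{equation}\label{eq:first}
\tr\varphi(W)=\sum_a\tr\big(\varphi(a)\rho(\partial_aW)\big).
\end{equation}
This vanishes for all $\varphi$ exactly when $\rho$ is a $J(W)$-module. It always vanishes for inner $\varphi$. So the subspace in question is the kernel of the linear map
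$$\Lambda_{\le N}\to\bigoplus_iE_{ii}^\vee,\qquad W\mapsto\big([\varphi]\mapsto\tr\varphi(W)\big).$$
This map is surjective by Lemma \ref{lem:jets}, which proves the first assertion.

For the second, note that $\dim E_{1k}=\dim E_{k1}$. This is tautological if $k=1$. If $k=2$, it holds because there are no homomorphisms between $P_1$ and $P_2$, and the Euler form of the hereditary algebra $\Lambda$ is symmetric. Choose bases $(\xi_p)$ of $E_{1k}^\vee$ and $(\eta_p)$ of $E_{k1}^\vee$, taking $\eta_p=\xi_p$ if $k=1$. Choose linear maps $u:P_1\to P_k$ and $v:P_k\to P_1$ with $\tr(uv)=1$. By Lemma \ref{lem:jets}, there are $x_p,y_p\in I\cap\Lambda_{\le6n^2+1}$ with
$$\ev(x_p)=\xi_p\otimes u,\qquad\ev(y_p)=\eta_p\otimes v.$$
Set $W=\sum_px_py_p\in\Lambda_{\le N}$. It lies in our subspace, since every derivation with values in $\End_\C(P)$ vanishes on $I^2$.

Let $\varphi$ and $\psi$ represent classes in $E_{1k}$ and $E_{k1}$. We view them as tangent vectors at the representation $\rho$ on $P$, and compute the mixed second derivative of $\tr\rho(W)$ in two ways. The first is to differentiate \eqref{eq:first}. The second is to use $\rho(x_p)=\rho(y_p)=0$. This gives
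\begin{align*}
\sum_a\tr\big(\psi(a)\varphi(\partial_aW)\big)
&=\sum_p\tr\big(\varphi(x_p)\psi(y_p)+\psi(x_p)\varphi(y_p)\big)\\
&=c\sum_p\xi_p([\varphi])\,\eta_p([\psi]),
\end{align*}
where $c=2$ if $k=1$, and $c=1$ if $k=2$. If $\varphi$ vanishes on all the $\partial_aW$, the left-hand side is zero for every $\psi$. Then $[\varphi]=0$, so $H^1C(P_1,P_k)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Fix $k\in\{1,2\}$ and dimension vectors $\alpha_1,\ldots,\alpha_k$, each of total dimension at most $n$. Let $U$ be the open subset of the product of the corresponding representation spaces which consists of tuples $(P_1,\ldots,P_k)$ of pairwise non-isomorphic simple modules. We may assume that it is non-empty. The connected group
$$K=\prod_{i=1}^kGL(\alpha_i)/\C^*$$
acts freely on $U$. The normal space to an orbit is $\bigoplus_iE_{ii}$, so
$$\dim U-\dim K=\sum_i\dim E_{ii}.$$

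Let $Y\subset U\times\Lambda_{\le N}$ be the set of points at which each $P_i$ is a $J(W)$-module and $H^1C(P_1,P_k)\neq0$. It is $K$-invariant, and it is closed by semicontinuity. By Lemma \ref{lem:fibre}, each fibre of $Y\to U$ is a proper closed subset of a linear space of codimension $\dim U-\dim K$. Therefore
$$\dim Y\le\dim\Lambda_{\le N}+\dim K-1.$$
The fibres of $Y\to\Lambda_{\le N}$ are unions of free $K$-orbits. So the closure of the image has dimension less than $\dim\Lambda_{\le N}$. Removing these closures, for the finitely many choices of $k$ and $\alpha_i$, leaves the required open set.
\end{proof}

\section{Spherical objects deform with the potential}

The argument in this section is standard obstruction theory, and works for any quiver. We give the details because the deformed modules need not be nilpotent, and because it is essential that they do not become acyclic.

\begin{prop}\label{prop:deform}
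Let $W_0\in\Lambda_{\le N}$, and let $V_1,\ldots,V_m$ be spherical finite modules over $\Gamma(W_0)$. There exist:
\begin{itemize}
\item a smooth irreducible affine variety $B$ with a point $b_0$;
\item a dominant morphism $B\to\Lambda_{\le N}$, written $b\mapsto W_b$, with $W_{b_0}=W_0$;
\item for each $j$, an algebraic family of finite $\Gamma(W_b)$-modules $V_{j,b}$ on the graded $R$-module underlying $V_j$, with $V_{j,b_0}=V_j$,
\end{itemize}
such that every $V_{j,b}$ is spherical.
\end{prop}
\begin{proof}
First consider a single module $V$. Let $Z_V$ be the affine scheme of triples $(W,d,\rho)$ satisfying \eqref{eq:MC}, where $W\in\Lambda_{\le N}$ and the underlying graded $R$-module is that of $V$. It is of finite type, as $\rho$ is determined by its values on generators. We claim that $Z_V\to\Lambda_{\le N}$ is smooth at the given point.

Let $\mathsf{A}'\to\mathsf{A}$ be a surjection of local Artinian $\C$-algebras with residue field $\C$, whose kernel $\mathfrak a$ is killed by the maximal ideal. Suppose that we have a potential $W$ over $\mathsf A'$, and a solution of \eqref{eq:MC} over $\mathsf A$, which reduce to the given point. Lift $d$ and the values of $\rho$ on generators arbitrarily to $\mathsf A'$. The failure of \eqref{eq:MC} is the element
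$$\kappa=\big(d^2,\ [d,\rho(-)]-\rho\circ d_W\big)\in C^2(V,V)\otimes\mathfrak a.$$
It is closed, and changing the lift alters it by an arbitrary coboundary (see Appendix \ref{sec:signs}). Since $H^2C(V,V)=0$, some lift has $\kappa=0$. The claim follows from the infinitesimal criterion for smoothness.

The fibre product of the $Z_{V_j}$ over $\Lambda_{\le N}$ is therefore smooth over $\Lambda_{\le N}$ at the given point $b_0$. Let $B$ be an irreducible affine open neighbourhood of $b_0$ on which the projection is smooth. This projection is open, and hence dominant.

The complexes $C(V_{j,b},V_{j,b})$ form a bounded complex of vector bundles on $B$. If such a complex is exact in some degree at $b_0$, then both differentials adjacent to that degree have constant rank near $b_0$. In our case the cohomology at $b_0$ lies in degrees $0$ and $3$, so every differential is adjacent to a degree in which the complex is exact. After shrinking $B$, the dimensions of all cohomology groups are therefore constant.
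\end{proof}

\section{Spherical objects become simple}\label{sec:simple}

In this section we prove Theorems \ref{thm:class} and \ref{thm:twists}. By Lemma \ref{lem:truncate}, we may assume that the spherical objects in question are finite modules $V_1,\ldots,V_m$ over $\Gamma(W_0)$, where $Q$ is symmetric and $W_0$ is polynomial. Let $n=\max_j\dim V_j$, and choose $N\ge12n^2+2$ with $W_0\in\Lambda_{\le N}$. Take $B$ as in Proposition \ref{prop:deform}. Let $B^\circ\subset B$ be the preimage of the open set from Proposition \ref{prop:generic}. It is open and dense.

\begin{lem}\label{lem:simple}
For $b\in B^\circ$, each $V_{j,b}$ is quasi-isomorphic to a shift of a simple $J(W_b)$-module $P_j$. If $P_i\not\cong P_j$, then $\RHom(P_i,P_j)=0$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:generic} and Lemma \ref{lem:duality}, the simple $J(W_b)$-modules of dimension at most $n$ are spherical, and non-isomorphic ones are mutually orthogonal. The triangulated category which they generate is thus the direct sum of the categories which they generate individually.

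The object $V=V_{j,b}$ belongs to this category, since the composition factors of its cohomology modules have dimension at most $n$. It is spherical, so it is non-zero and indecomposable. It therefore lies in the subcategory generated by a single simple module $P$. As $\Hom^1(P,P)=0$, each $H^k(V)$ is a direct sum of copies of $P$.

We finish with the comparison of top and bottom cohomology which is familiar from the case of cotangent bundles \cite{FSS}. Let $p\le q$ be the least and greatest degrees in which $V$ has cohomology. There is a non-zero map $H^q(V)\to H^p(V)$, and the composition
$$V\to H^q(V)[-q]\to H^p(V)[-q]\to V[p-q]$$
is non-zero on $H^q$. A spherical object has no endomorphisms of negative degree, so $p=q$. Hence $V\cong P^{\oplus c}[-p]$ for some $c$, and $c=1$ because $\Hom^0(V,V)=\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Take $m=1$, with $V_1$ representing $F$, and choose $b\in B^\circ$. The class of a finite module depends only on the underlying graded $R$-module. So $[F]=[V_1]=[V_{1,b}]$. By Lemma \ref{lem:simple} this is, up to sign, the dimension vector of the non-zero module $P_1$.
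\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twists}]
Let $\Gamma_B$ be the Ginzburg algebra over $\C[B]$ of the family of potentials $W_b$. Our families define dg $\Gamma_B$-modules $\mathbf V_j$ which are perfect over $\C[B]$. The bimodule resolution of Section \ref{sec:complexes} exists over $\C[B]$ and is finite. Consequently, for $\Gamma_B$-modules which are perfect over $\C[B]$, the complex $\RHom$ is perfect over $\C[B]$ and commutes with derived restriction to points of $B$. For such a module $\mathbf E$, the modules
\begin{gather*}
\Cone\big(\RHom(\mathbf V_j,\mathbf E)\otimes_{\C[B]}\mathbf V_j\to\mathbf E\big),\\
\Cone\big(\mathbf E\to\RHom(\mathbf E,\mathbf V_j)^\vee\otimes_{\C[B]}\mathbf V_j\big)[-1]
\end{gather*}
are again perfect over $\C[B]$. Their fibres at $b$ are the twist and the inverse twist of $\mathbf E_b$ in $V_{j,b}$. Iterating, we obtain a module $\Phi(\mathbf V_j)$ whose fibre at $b$ is $\Phi_b(V_{j,b})$. Here $\Phi_b$ is the given word in the twists $T_{V_{i,b}}$.

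By hypothesis, the fibre of $\RHom(\mathbf V_j,\Phi(\mathbf V_j))$ at $b_0$ has cohomology $\C\oplus\C[-3]$, and a generator in degree $0$ is an isomorphism. A minimal free complex representing it near $b_0$ has terms only in degrees $0$ and $3$, and so has zero differential. After shrinking $B$, the generator therefore extends to a morphism $\mathbf V_j\to\Phi(\mathbf V_j)$. Its cone is perfect over $\C[B]$ and has acyclic fibre at $b_0$, so it vanishes near $b_0$. As $B^\circ$ is dense, we can choose $b\in B^\circ$ such that
$$\Phi_b(V_{j,b})\cong V_{j,b}\qquad\text{for all }j.$$

Write $i\sim j$ if $P_i\cong P_j$, in the notation of Lemma \ref{lem:simple}. The twist in $V_{i,b}$ sends $V_{j,b}$ to $V_{j,b}[-2]$ if $i\sim j$, and fixes it otherwise. Hence
$$\Phi_b(V_{j,b})\cong V_{j,b}[-2\nu_j],\qquad\nu_j=\sum_{j_p\sim j}\epsilon_p.$$
A non-zero bounded complex is not isomorphic to a non-trivial shift of itself, so $\nu_j=0$ for every $j$. Finally, $i\sim j$ implies $[F_i]=\pm[F_j]$. Thus the set of indices $j$ with $[F_j]=\pm\gamma$ is a union of equivalence classes, and the result follows by summing over them.
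\end{proof}

\section{Proper modules over the wrapped Fukaya category}\label{sec:wrapped}

In this section we prove Proposition \ref{prop:wrapped}. We use the following results.

\begin{enumerate}
\item\label{it:CY} The wrapped category of a Weinstein manifold is generated by cocores, and is non-degenerate \cite{CDGG,GPS}. It is therefore homologically smooth, and the cyclic open--closed map gives it a strong smooth Calabi--Yau structure \cite{Ganatra}.
\item\label{it:BD} Over a smooth category, every module with finite-dimensional cohomology on each object is perfect. A strong smooth Calabi--Yau structure induces a strong proper one, of the same dimension, on the category of these modules \cite[Theorem 3.1]{BravDyckerhoff}.
\item\label{it:Kunneth} Write $M^-$ for $M$ with the opposite Liouville form. The K\"unneth functor identifies perfect $\cW(M^-\times M)$-modules with perfect $\cW(M)$-bimodules. The diagonal Lagrangian $\Delta$ corresponds to the diagonal bimodule, up to shift \cite{GPS}.
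\item\label{it:Lazarev} Let $X$ be a Weinstein manifold of dimension $2d$, and give its wrapped category the $\Z/2$-grading by orientations. There is a homomorphism $H^d(X;\Z)\to K_0(\cW(X))$ which takes the Poincar\'e dual of an exact Lagrangian brane to the class of that brane \cite{Lazarev}.
\end{enumerate}

\begin{lem}\label{lem:euler}
If the intersection form on $H_3(M;\Z)$ vanishes, then $\chi(S,T)=0$ for all $S,T\in\cP(M)$.
\end{lem}
\begin{proof}
Let $T^\vee$ be the linear dual of the right $A$-module $T$. The formula
$$\mathcal E\mapsto\chi\big(S\otimes_A\mathcal E\otimes_AT^\vee\big),$$
in which the tensor products are derived, defines a homomorphism from the Grothendieck group of perfect $\Z/2$-graded $A$-bimodules to $\Z$. Its value on the diagonal bimodule is $\chi(S,T)$, because the dual of $S\otimes_AT^\vee$ is $\RHom_A(S,T)$. By (\ref{it:Kunneth}) and (\ref{it:Lazarev}), it suffices to show that the Poincar\'e dual of $\Delta$ is torsion in $H^6(M^-\times M;\Z)$.

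Since $M$ has the homotopy type of a finite $3$-complex,
$$H_6(M^-\times M;\Q)=H_3(M;\Q)\otimes H_3(M;\Q).$$
The intersection number of $\Delta$ with $\alpha\times\beta$ is $\pm\alpha\cdot\beta$, which is zero by hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wrapped}]
The algebra $A$ is Morita equivalent to $\cW(M)$. By (\ref{it:CY}) and (\ref{it:BD}), the category $\cP(M)$ is proper and has a strong proper Calabi--Yau structure of dimension $3$.

Connectivity says that $H^k(A)=0$ for $k>0$. Hence $\cP(M)$ has a bounded $t$-structure whose heart is the category of finite-dimensional $H^0(A)$-modules. Given finitely many objects of $\cP(M)$, let $\cS$ consist of the distinct composition factors of their cohomology modules. The given objects lie in $\langle\cS\rangle$. The first two conditions for $\cS$ to be balanced hold because its members are simple objects of the heart, and the third holds by Lemma \ref{lem:euler}.
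\end{proof}

\appendix

\section{Signs}\label{sec:signs}

We check the two assertions about $\kappa$ made in the proof of Proposition \ref{prop:deform}. Write
$$\kappa_0=d^2,\qquad\kappa_1(x)=[d,\rho(x)]-\rho(d_Wx).$$
The map $\kappa_1$ is a derivation of degree $1$. We have $[d,\kappa_0]=0$, and
\begin{align*}
(\delta\kappa_1)(x)&=[d,\kappa_1(x)]+\kappa_1(d_Wx)\\
&=[d^2,\rho(x)]-[d,\rho(d_Wx)]+[d,\rho(d_Wx)]-\rho(d_W^2x)\\
&=(\ad\kappa_0)(x).
\end{align*}
Thus $D\kappa=0$. As $\kappa$ has coefficients in $\mathfrak a$, the operator $D$ here may be replaced by its reduction modulo the maximal ideal, which is the differential of $C(V,V)$.

Now let $(f,\varphi)\in C^1(V,V)\otimes\mathfrak a$, and replace $(d,\rho)$ by $(d+f,\rho-\varphi)$. Since $\mathfrak a^2=0$, the map $\rho-\varphi$ is again a graded action. The change in $\kappa_0$ is $[d,f]$. The change in $\kappa_1(x)$ is
$$[f,\rho(x)]-[d,\varphi(x)]+\varphi(d_Wx)=(\ad f-\delta\varphi)(x).$$
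So $\kappa$ changes by $D(f,\varphi)$.

\begin{thebibliography}{99}

\bibitem{Abouzaid} M.~Abouzaid, \emph{On the wrapped Fukaya category and based loops}, J. Symplectic Geom. 10 (2012).

\bibitem{AbouzaidSmith} M.~Abouzaid and I.~Smith, \emph{Exact Lagrangians in plumbings}, Geom. Funct. Anal. 22 (2012).

\bibitem{BEE} F.~Bourgeois, T.~Ekholm and Y.~Eliashberg, \emph{Effect of Legendrian surgery}, Geom. Topol. 16 (2012).

\bibitem{BravDyckerhoff} C.~Brav and T.~Dyckerhoff, \emph{Relative Calabi--Yau structures}, Compos. Math. 155 (2019).

\bibitem{Bridgeland} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem{BKL} J.~Bryan, S.~Katz and N.~C.~Leung, \emph{Multiple covers and the integrality conjecture for rational curves in Calabi--Yau threefolds}, J. Algebraic Geom. 10 (2001).

\bibitem{CPU} K.~Chan, D.~Pomerleano and K.~Ueda, \emph{Lagrangian torus fibrations and homological mirror symmetry for the conifold}, Comm. Math. Phys. 341 (2016).

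\bibitem{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{Davison} B.~Davison, \emph{Refined invariants of finite-dimensional Jacobi algebras}, arXiv:1903.00659.

\bibitem{EGL} Y.~Eliashberg, S.~Ganatra and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem{FSS} K.~Fukaya, P.~Seidel and I.~Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008).

\bibitem{Ganatra} S.~Ganatra, \emph{Cyclic homology, $S^1$-equivariant Floer cohomology and Calabi--Yau structures}, Geom. Topol. 27 (2023).

\bibitem{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem{Ginzburg} V.~Ginzburg, \emph{Calabi--Yau algebras}, arXiv:math/0612139.

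\bibitem{HaraWemyss} W.~Hara and M.~Wemyss, \emph{Spherical and semibrick classifications}, arXiv:2205.11552.

\bibitem{HuaToda} Z.~Hua and Y.~Toda, \emph{Contraction algebra and invariants of singularities}, Int. Math. Res. Not. (2018).

\bibitem{KeatingSmith} A.~Keating and I.~Smith, \emph{Symplectomorphisms and spherical objects in the conifold smoothing}, arXiv:2301.10525.

\bibitem{KSNotes} M.~Kontsevich and Y.~Soibelman, \emph{Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry}, arXiv:math/0606241.

\bibitem{KSStability} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem{Lazarev} O.~Lazarev, \emph{Geometric and algebraic presentations of Weinstein domains}, arXiv:1910.01101.

\bibitem{Li} Y.~Li, \emph{Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres}, arXiv:1907.09257.

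\bibitem{SeidelBook} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{SeidelDilations} P.~Seidel, \emph{Disjoinable Lagrangian spheres and dilations}, Invent. Math. 197 (2014).

\bibitem{SeidelSolomon} P.~Seidel and J.~Solomon, \emph{Symplectic cohomology and $q$-intersection numbers}, Geom. Funct. Anal. 22 (2012).

\bibitem{SeidelThomas} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem{SmithThomas} I.~Smith and R.~Thomas, \emph{Symplectic surgeries from singularities}, arXiv:math/0212213.

\bibitem{STY} I.~Smith, R.~Thomas and S.-T.~Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. 62 (2002).

\bibitem{SmithWemyss} I.~Smith and M.~Wemyss, \emph{Double bubble plumbings and two-curve flops}, Selecta Math. 29 (2023).

\bibitem{VdB} M.~Van den Bergh, \emph{Calabi--Yau algebras and superpotentials}, Selecta Math. 21 (2015).

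\end{thebibliography}

\end{document}
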